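\documentclass[11pt]{article}
\usepackage{appendix,amsfonts,amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\no}{\noindent}
\def\eps{\varepsilon}
\def\ha{\widehat}
\def\til{\widetilde}
\def\lin{\overline}
\def\sem{\setminus}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\WP}{WP}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Ree}{Re}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title{SLE and the Cameron--Martin group of the welding}
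\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The welding of an SLE$_\kappa$ loop, $0<\kappa<4$, is a random homeomorphism $h$ of the circle. Its law is known to be quasi-invariant under composition with Weil--Petersson homeomorphisms. We prove the converse: if two circle homeomorphisms $\phi$ and $\psi$ are not both in the Weil--Petersson class, then the laws of $\phi\circ h\circ\psi$ and $h$ are mutually singular. The proof is based on the action of circle maps on hulls that Rohde and Zhan developed for backward SLE, which we extend to quasisymmetric maps and study through the Schwarzian derivative.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Introduction and results}

The theorem of Cameron and Martin has two halves. Translation by a path of finite Dirichlet energy changes Wiener measure into an equivalent measure, and translation by any other path changes it into a singular one. This paper proves the second half for SLE.

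Curves cannot be added, but their weldings can be composed. If a Jordan curve separates $0$ from $\infty$, and $f$ and $g$ are Riemann maps onto its two sides, then its welding is the circle homeomorphism $h=g^{-1}\circ f$. When the curve is an SLE$_\kappa$ loop \cite{Zhan}, we call $h$ an SLE$_\kappa$ welding (see Section \ref{known}). The natural counterpart of the paths of finite energy is the Weil--Petersson group $\WP$. It consists of the weldings of the loops of finite Loewner energy \cite{Wang}, and this energy is the Onsager--Machlup functional of the SLE loop measure \cite{CW}.

Fan and Sung \cite{FS} proved that the law of $h$ is quasi-invariant under left and right composition with $\WP$. Independently, Baverez and Jego \cite{BJ} found the Radon--Nikodym derivative for analytic diffeomorphisms. The relation of these measures to K\"ahler geometry and relative entropy is pursued in \cite{Cai,CHY}. To our knowledge it has remained open whether any homeomorphism outside $\WP$ preserves the measure class. The proof in \cite{FS} writes $h$ as a function of two Gaussian fields, following Sheffield \cite{She}, and applies a Hilbert--Schmidt criterion to the fields. It cannot be run backwards: $h$ does not determine the fields, and singular measures may have equivalent images.

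Our main result identifies the group.

\begin{Theorem}\label{main}
Let $\kappa\in(0,4)$, let $h$ be an SLE$_\kappa$ welding, and let $\phi,\psi$ be orientation-preserving homeomorphisms of the circle. If $\phi,\psi\in\WP$, then the laws of $\phi\circ h\circ\psi$ and $h$ are equivalent. Otherwise they are mutually singular.
\end{Theorem}

The first assertion is the theorem of \cite{FS}, and the second is new. No regularity of $\phi$ or $\psi$ is assumed. At $\kappa=4$ we prove the second assertion only for quasisymmetric $\phi$ and $\psi$. We also obtain the exact symmetries of the law.

\begin{Corollary}\label{sym}
Let $\kappa\in(0,4)$. Then $\phi\circ h\circ\psi$ has the law of $h$ if and only if $\phi$ and $\psi$ are rotations.
\end{Corollary}

The central step uses very little about SLE (see Definition \ref{def-tight} for the terms).

\begin{Theorem}\label{general}
Let $h$ be a random welding of a conformally removable curve. Suppose that its law is invariant under right composition with rotations and has tight Schwarzian. If $\psi$ is quasisymmetric and $\psi\notin\WP$, then the laws of $h\circ\psi$ and $h$ are mutually singular.
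\end{Theorem}

We start from an idea of Rohde and Zhan \cite{RZ}. To study the symmetry of the backward SLE welding, they let an analytic circle map act on an arbitrary hull, however rough, in such a way that the welding is changed by composition. Related actions are Kirillov's on univalent functions \cite{Kir} and the right translations of the universal Teichm\"uller space. We define this action $f\mapsto f*u$ for a quasiconformal extension $u$ of $\psi$, and use two properties of it. First, it is holomorphic in $f$, so that averaging over rotations of $f$ gives its value at the identity map. Second, it carries the Schwarzian derivative of $f$ from $u(y)$ to $y$, with an error whose size is controlled independently of the hull. For $\psi\notin\WP$ these properties produce linear statistics of the Schwarzian that are tight for $h$ and unbounded for $h\circ\psi$. We never need to estimate a variance under the law of $h\circ \psi$.

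\subsection{Notation}

Let $\D$ be the unit disc, $\TT=\partial\D$, and $\D^*=\ha\C\sem\lin\D$. Let $\Homeo$ be the group of orientation-preserving homeomorphisms of $\TT$, and $R_\theta$ the rotation by $\theta$. The Beltrami coefficient of a quasiconformal map $V$ is $\mu_V$. Let $\cS$ be the class of univalent functions $f(z)=z+O(z^2)$ on $\D$. For $f\in\cS$ and $|\zeta|\le1$, let $f_\zeta(z)=f(\zeta z)/\zeta$, with $f_0=\id$.

Let $d\rho=(1-|z|^2)^{-2}dA$ be the hyperbolic area, and $\Delta(y)=\{z:|z-y|<\frac12|1-\lin yz|\}$. For holomorphic $S$ on $\D$, put $\ha S(z)=(1-|z|^2)^2S(z)$. Let $A^2$ be the Hilbert space of such $S$ with $\ha S\in L^2(\rho)$. The mean value inequality gives
\begin{equation}\label{mean}
|\ha S(y)|^2\le C\int_{\Delta(y)}|\ha S|^2\,d\rho .
\end{equation}
The Schwarzian derivative of $f$ is $S_f$. For univalent $f$ we have the Kraus--Nehari bound $|\ha S_f|\le6$. A \emph{test functional} is a map $\ell(S)=\int S\,d\lambda$, where $\lambda$ is a finite complex measure with compact support in $\D$. Its norm on $A^2$ is $\|\ell\|$.

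A homeomorphism belongs to $\WP$ if it has a quasiconformal extension $u$ to $\D$ with $\mu_u\in L^2(\rho)$. These maps form a group \cite{TT}. By Shen's theorem \cite{Shen}, $\psi\in\WP$ if and only if $\psi$ is absolutely continuous and $\log|\psi'|\in H^{1/2}(\TT)$.

Section \ref{action} is deterministic and constructs the statistics. Section \ref{weldings} collects what we need about SLE weldings. The three results above are proved in Section \ref{singular}, which ends with some questions. The appendices contain a lemma on multiplicative chaos and a lemma on the group $\WP$.

\section{Action of Circle Maps on Hulls}\label{action}

In this section $u$ is a $K$-quasiconformal self-map of $\D$ with boundary values $\psi$. Constants may depend on $u$, but never on $f\in\cS$.

\subsection{Lifts of quasisymmetric maps}

\begin{Definition}\label{lift}
For $f\in\cS$, let $V$ be a quasiconformal map of $\ha\C$ that fixes $\infty$, has the Beltrami coefficient of $(f\circ u)^{-1}$ on $f(\D)$, and has Beltrami coefficient $0$ on the hull $\ha\C\sem f(\D)$. Then $V\circ f\circ u$ is conformal. We normalize $V$ by an affine map so that
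$$f*u:=V\circ f\circ u\in\cS .$$
\end{Definition}

\no{\bf Remarks.}
\begin{enumerate}
\item If $u$ is conformal near $\TT$, then $V$ is conformal near the hull. Up to the change of variable $1/z$, it is then the map of \cite[Theorem 2.2]{RZ}.
\item Suppose $f(\D)$ is a Jordan domain with welding $h=g^{-1}\circ f$. Then $V\circ g$ is conformal on $\D^*$, and $(V\circ g)^{-1}\circ(f*u)=h\circ\psi$ on $\TT$.
\item In particular, $\id*u$ solves the welding problem for $\psi$. Quasicircles are removable, so $S_{\id*u}$ depends only on $\psi$.
\end{enumerate}

\begin{Lemma}\label{holo}
Let $f\in\cS$.
\begin{enumerate}
\item[(i)] For $z\in\D$, the function $\zeta\mapsto S_{f_\zeta*u}(z)$ on $\lin\D$ is holomorphic in $\D$ and continuous along every radius.
\item[(ii)] If $|\zeta|<1$, then $S_{f_\zeta*u}-S_{\id*u}\in A^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $|\zeta|<1$, and extend $f_\zeta$ to a quasiconformal map of $\ha\C$ that fixes $\infty$. Let $\sigma_\zeta$ be its Beltrami coefficient on $\D^*$. Let $w_\zeta$ fix $0,1,\infty$ and have Beltrami coefficient $\mu_{u^{-1}}$ on $\D$ and $\sigma_\zeta$ on $\D^*$. The map $V\circ f_\zeta$ has the same coefficient. So $f_\zeta*u=w_\zeta\circ u$ up to an affine map.

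(i) The maps $f_\zeta$ form a holomorphic motion of $\lin\D\cup\{\infty\}$. By Slodkowski's theorem \cite{Slod} we can choose the extensions so that $\sigma_\zeta$ is holomorphic in $\zeta$. Then $w_\zeta$ is holomorphic in $\zeta$ by \cite{AB}, and so is $S_{f_\zeta*u}(z)$.

Now let $|\zeta|=1$ and $r\uparrow1$. We may replace $f_{r\zeta}$ by $z\mapsto f(r\zeta z)$, whose image increases to $f(\D)$. The Beltrami coefficients in Definition \ref{lift} are then bounded by $\|\mu_u\|_\infty$ and converge in measure to the one for $z\mapsto f(\zeta z)$. Hence the normalized solutions converge, and so do the Schwarzians.

(ii) Since $f_\zeta$ is univalent in a larger disc, we can choose the extension so that $\sigma_\zeta=0$ near $\TT$. Take $\sigma_0=0$ and $F=w_0\circ u$. Then $\Phi=w_\zeta\circ w_0^{-1}$ is conformal near the compact set $\lin{F(\D)}\subset\C$. The difference in (ii) equals $(S_\Phi\circ F)F'^2$, and $S_\Phi\circ F$ is bounded. For any bounded univalent $F$,
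\begin{equation}\label{area}
\int_\D|F'|^4(1-|z|^2)^2\,dA\le \sup_\D\big(|F'|(1-|z|^2)\big)^2\cdot\mbox{area}(F(\D))<\infty .
\end{equation}
This proves (ii).
\end{proof}

The convergence argument in (i) also shows that $f\mapsto f_r*u$ is continuous on $\cS$ for $r<1$. So $f\mapsto f*u$ is Borel.

\subsection{Transport of the Schwarzian derivative}

The next lemma is a special case of the Reich--Strebel inequality (see \cite{GL}).

\begin{Lemma}\label{four}
Let $V$ be a $K$-quasiconformal map of $\ha\C$. Let $q=(q_1,\dots,q_4)$ be distinct points of $\C$, and $\varphi_q(\xi)=\prod_j(\xi-q_j)^{-1}$. Then the hyperbolic distance in $\C\sem\{0,1\}$ between the cross ratios of $q$ and $V(q)$ is at most
$$C(K)\int|\mu_V||\varphi_q|\,dA\Big/\int|\varphi_q|\,dA .$$
\end{Lemma}

\begin{proof}
Lift $V$ to the tori that are branched over $q$ and $V(q)$. The measure $|\varphi_q|dA$ lifts to the flat area. By the length-area argument, the extremal length of each closed curve is multiplied by at most the average of $(1+|\mu_V|)/(1-|\mu_V|)$ for this area. The logarithm of the supremum of these ratios is the hyperbolic distance between the moduli of the marked tori. The map from the modulus to the cross ratio is a local isometry.
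\end{proof}

Let $\mu=|\mu_u|$, and let $\mu^\#(y)$ be the essential supremum of $\mu$ on $\Delta(y)$. For univalent $F$ define
$$T_Fv(y)=\int_{\D\sem\Delta(y)}\left(\frac{(1-|y|^2)(1-|z|^2)|F'(y)F'(z)|}{|F(y)-F(z)|^2}\right)^2v(z)\,d\rho(z).$$
The kernel is symmetric. It is unchanged if $F$ is followed by a M\"obius map, and it is covariant under automorphisms of $\D$. For $F\in\cS$,
\begin{equation}\label{T0}
T_Fv(0)=\int_{1/2\le|z|<1}\frac{|F'|^2}{|F|^4}\,v\,dA .
\end{equation}
Since $|F|\ge2/9$ on this annulus, the substitution $\xi=F(z)$ shows that $T_F1(0)$ is at most an absolute constant. By covariance the same holds for $T_F1(y)$, for all $y$ and $F$.

\begin{Proposition}\label{transport}
There is a bounded measurable function $\beta$ on $\D$, depending only on $u$, such that for all $f\in\cS$ and $y\in\D$,
$$\big|\ha S_{f*u}(y)-\beta(y)\ha S_f(u(y))\big|\le C\big(\mu^\#+T_{f*u}\mu+T_{\id}\mu\big)(y).$$
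\end{Proposition}

\begin{proof}
Let $F=f*u$ and $U=V^{-1}$, so that $U\circ F=f\circ u$. We have $|\mu_U|=\mu\circ F^{-1}$ on $F(\D)$, and $\mu_U=0$ elsewhere. We use the automorphisms $z\mapsto(z+a)/(1+\lin az)$, with $a=y$ and $a=u(y)$, and renormalize $F$ and $f$ by affine maps. This reduces the claim to the case $y=u(y)=0$ with $F,f\in\cS$. All constants below depend only on $K$. Extend $u$ to $\ha\C$ by reflection, and put
$$\eps_0=(\mu^\#+T_{\id}\mu)(0),\qquad \eps_1=(\mu^\#+T_F\mu)(0).$$

The maps $u$ in question form a compact family, and so does $\cS$. Choose $r\le1/4$ such that $|u|\le1/2$ on $\{|z|\le r\}$. Let $p=(0,r/2,-r/2)$, and let $x$ range over the circle $|x|=r$. The quadruples $(p,x)$ and $F(p,x)$ range over compact sets of quadruples of distinct points.

For $q=F(p,x)$ we have $|\varphi_q(\xi)|\le C|\xi|^{-4}$ outside $F(\Delta(0))$. So (\ref{T0}) gives $\int|\mu_U||\varphi_q|\,dA\le C\eps_1$. For $q=(p,x)$ we get $\int|\mu_u||\varphi_q|\,dA\le C\eps_0$ in the same way, because the integral over $\D^*$ is at most $C\int_\D\mu\,dA$.

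Let $M$ be the M\"obius map that agrees with $u$ on $p$, and $N$ the one that agrees with $U$ on $F(p)$. Since $U(F(p))=f(u(p))$, both range over compact sets of M\"obius maps. Lemma \ref{four} now gives, in the spherical metric,
\begin{equation}\label{close}
u(x)=M(x)+O(\eps_0),\qquad U(F(x))=N(F(x))+O(\eps_1).
\end{equation}

Let $\delta=\delta(K)$ be small. If $\eps_0>\delta$, set $\beta(0)=0$. Otherwise set $\beta(0)=M'(0)^2$. If $\eps_0>\delta$ or $\eps_1>\delta$, the claim follows from the Kraus--Nehari bound. So suppose that both are at most $\delta$.

By (\ref{close}), the curve $M(x)$ lies in $\{|z|<3/4\}$ and winds once around $0$. As $M(0)=0$, the argument principle shows that $M$ has no pole in $\{|z|\le r\}$. So it maps this disc into $\{|z|<3/4\}$, and $G=N^{-1}\circ f\circ M$ is meromorphic and injective there, with $G(0)=0$. From (\ref{close}) and $U\circ F=f\circ u$ we get
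$$G(x)=F(x)+O(\eps_0+\eps_1),\qquad |x|=r.$$
By the argument principle again, $G$ has no pole in the disc. Cauchy's estimates give $S_G(0)=S_F(0)+O(\eps_0+\eps_1)$. Finally, $S_G(0)=M'(0)^2S_f(0)$.
\end{proof}

\subsection{Test functionals}

The right side in Proposition \ref{transport} need not be square integrable, so we measure it by truncated norms. For bounded measurable $v$ and $n\ge1$, let
$$A_n(v)=\sup\Big\{\int_E|v|^2\,d\rho:\ \rho(E)\le n\Big\}.$$
Then $A_n^{1/2}$ is a norm, and $A_n(v)\uparrow\int|v|^2d\rho$. Moreover $\int|v|^2\chi\,d\rho\le A_n(v)$ whenever $0\le\chi\le1$ and $\int\chi\,d\rho\le n$.

Let $T$ be an operator with a symmetric nonnegative kernel and $T1\le C$. For $\rho(E)\le n$ we may take $\chi=T1_E/C$. Together with $|Tv|^2\le C\,T|v|^2$, this gives
\begin{equation}\label{schur}
\int_ET|v|^2\,d\rho\le CA_n(v),\qquad A_n(Tv)\le C^2A_n(v).
\end{equation}

\begin{Lemma}\label{extension}
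Let $\psi$ be quasisymmetric, and let $S=S_{\id*u}$, which depends only on $\psi$. The extension $u$ can be chosen so that
$$A_n(\mu^\#)\le C(1+A_n(\ha S)),\qquad n\ge1.$$
If $\psi\notin\WP$, then $A_n(\ha S)\to\infty$.
\end{Lemma}

\begin{proof}
Suppose first that $\ha S$ does not tend to $0$ at $\TT$. By (\ref{mean}), there are infinitely many disjoint discs $\Delta(y_j)$ on each of which $\int|\ha S|^2d\rho\ge c>0$. So $1+A_n(\ha S)\ge c'n$. Since $A_n(\mu^\#)\le n$, any extension will do.

Suppose now that $\ha S\to0$ at $\TT$. Write $F=\id*u=V\circ u$. We use the boundary version of the Ahlfors--Weill extension, due to Becker and Pommerenke \cite{BP,Bec}: a conformal map $F$ onto a Jordan domain with $\limsup_{|z|\to1}|\ha S_F(z)|<2$ has a quasiconformal extension $\til F$ such that
$$|\mu_{\til F}(1/\lin z)|=\tfrac12|\ha S_F(z)|\quad\mbox{for $z\in\D$ near $\TT$}.$$
The map $V^{-1}\circ\til F$ is a quasiconformal self-map of $\D^*$ with boundary values $\psi$, and $V$ is conformal on $\D^*$. We take its reflection in $\TT$ as the new $u$. Then $\mu=\frac12|\ha S|$ outside a compact set.

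By (\ref{mean}), outside a larger compact set $\mu^\#(y)^2$ is at most a constant times the integral of $|\ha S|^2$ over a hyperbolic disc of fixed radius about $y$. The first inequality in (\ref{schur}) gives the stated bound. If $A_n(\ha S)$ is bounded, then $\mu\in L^2(\rho)$, so $\psi\in\WP$.
\end{proof}

\begin{Theorem}\label{tests}
Let $\psi$ be quasisymmetric and $\psi\notin\WP$. There are an extension $u$, test functionals $\ell_n,\ell_n'$ with uniformly bounded norms, and numbers $a_n\to\infty$, such that the functions
$$H_n(f)=\frac{\ell_n(S_{f*u})-\ell_n'(S_f)}{a_n}$$
have the following properties.
\begin{enumerate}
\item[(i)] $\sup_n\sup_{f\in\cS}|H_n(f)|<\infty$.
\item[(ii)] For every $f\in\cS$ and $\chi\in L^1[0,2\pi]$,
$$\int_0^{2\pi}\chi(\theta)H_n(f_{e^{i\theta}})\,d\theta\to\int_0^{2\pi}\chi(\theta)\,d\theta .$$
\end{enumerate}
\end{Theorem}

\begin{proof}
Take $u$ from Lemma \ref{extension}, and let $S_0=S_{\id*u}$. Choose compact sets $E_n$ with $\rho(E_n)\le n$ and
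$$a_n^2:=\int_{E_n}|\ha S_0|^2d\rho\ge\tfrac12A_n(\ha S_0).$$
Then $a_n\to\infty$. Let $\nu_n=1_{E_n}\lin{\ha S_0}/a_n$, which is a unit vector of $L^2(\rho)$, and define
$$\ell_n(S)=\int\nu_n\,\ha S\,d\rho,\qquad \ell_n'(S)=\int\nu_n\,\beta\,(\ha S\circ u)\,d\rho .$$
Clearly $\|\ell_n\|\le1$ and $\ell_n(S_0)=a_n$. The sets $u^{-1}(\Delta(z))$ have bounded hyperbolic diameter, hence bounded $\rho$-measure. So (\ref{mean}) and Fubini's theorem give $\int|\ha S\circ u|^2d\rho\le C\int|\ha S|^2d\rho$. Thus $\|\ell_n'\|\le C$.

(i) Let $e_f$ be the left side in Proposition \ref{transport}. By Cauchy--Schwarz, $|H_n(f)|\le A_n(e_f)^{1/2}/a_n$. Since $\mu\le\mu^\#$ almost everywhere, Proposition \ref{transport}, (\ref{schur}) and Lemma \ref{extension} give
$$A_n(e_f)\le CA_n(\mu^\#)\le C(1+a_n^2).$$

(ii) By (i) and Lemma \ref{holo} (i), the functions $\zeta\mapsto H_n(f_\zeta)$ are uniformly bounded and holomorphic in $\D$, with radial limits $H_n(f_{e^{i\theta}})$. For $|\zeta|<1$,
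$$H_n(f_\zeta)-1=\frac{\ell_n(S_{f_\zeta*u}-S_0)-\ell_n'(S_{f_\zeta})}{a_n}\to0,$$
because $S_{f_\zeta*u}-S_0\in A^2$ by Lemma \ref{holo} (ii), and $S_{f_\zeta}$ is bounded. So the Fourier coefficients of $\theta\mapsto H_n(f_{e^{i\theta}})$ converge to those of the constant $1$. By (i), this implies (ii).
\end{proof}

\section{SLE Weldings}\label{weldings}
\subsection{Definition and known results}\label{known}

Suppose $h\in\Homeo$ is the welding of a conformally removable Jordan curve. Then there is exactly one way to write $h=g^{-1}\circ f$, where $f\in\cS$ and $g$ map $\D$ and $\D^*$ conformally onto the two sides of a Jordan curve, and $g(\infty)=\infty$. We write $f=f[h]$. Note that
\begin{equation}\label{rot}
f[h\circ R_\theta]=f[h]_{e^{i\theta}} .
\end{equation}
If $h\circ\psi$ is also the welding of a removable curve, and $u$ is a quasiconformal extension of $\psi$, then Remark 2 after Definition \ref{lift} gives
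\begin{equation}\label{comp}
f[h\circ\psi]=f[h]*u .
\end{equation}

\begin{Definition}\label{def-tight}
Let $\PP$ be a Borel probability measure on $\Homeo$ that is carried by weldings of removable curves. It has \emph{tight Schwarzian} if
$$\lim_{R\to\infty}\ \sup_{\|\ell\|\le1}\PP\big(|\ell(S_{f[h]})|>R\big)=0,$$
where $\ell$ ranges over the test functionals.
\end{Definition}

Let $\kappa\in(0,4]$, $\gamma=\sqrt\kappa$, and $c=1+6(\gamma/2+2/\gamma)^2$. Restrict the SLE$_\kappa$ loop measure to the loops that separate $0$ from $\infty$. Modulo dilations this is a finite measure, and we normalize it to have mass one. Choose the Riemann maps fixing $0$ and $\infty$ with independent uniform rotations. The resulting $h=g^{-1}\circ f$ is an SLE$_\kappa$ welding. From now on its law is denoted by $\PP$, except in the proof of Theorem \ref{general}. We use the following four facts.

\begin{enumerate}
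\item[(F1)] The loop is a.s.\ removable (\cite{RS,JS} for $\kappa<4$, and \cite{KMS} for $\kappa=4$). The law $\PP$ is invariant under rotations on both sides. It is invariant under $h\mapsto h^{-1}$, since the loop measure is invariant under $z\mapsto1/\lin z$ \cite{Zhan}.

\item[(F2)] (\cite[Theorem 1.2]{FS}.) If $\kappa<4$ and $\psi\in\WP$, the laws of $h\circ\psi$ and $\psi\circ h$ are absolutely continuous with respect to $\PP$.

\item[(F3)] (\cite[Theorem 1.2 and Corollary 1.3]{BJ}, written in Fourier modes.) Define polynomials $P_n$ in the Taylor coefficients of $f$ by
\begin{equation}\label{Pn}
\frac c{12}S_f+\Big(\frac{f'}f\Big)^2=\frac1{z^2}\Big(1+\sum_{n\ge1}P_nz^n\Big).
\end{equation}
Let $n\ge2$, and let $\psi_t$ be the flow on $\TT$ of the vector field $(z^{n+1}-z^{1-n})\partial_z$. For every polynomial $G$ in the coefficients of $f$ and their conjugates,
$$\frac d{dt}\Big|_{t=0}\EE\, G(f[h\circ\psi_t])=2\,\EE\,[G\Ree P_n].$$

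\item[(F4)] (\cite{AHS,ACSW}, building on \cite{She}.) Let $\kappa<4$. Let $m_1,m_2$ be the chaos measures $e^{\gamma X_j/2}|dz|$ of two independent centered Gaussian fields on $\TT$ with covariance $-2\log|z-w|$. Consider the homeomorphism that carries $m_1/m_1(\TT)$ to $m_2/m_2(\TT)$ and sends $1$ to a point sampled from $m_2/m_2(\TT)$. Its law is equivalent to $\PP$.
\end{enumerate}

\subsection{Tightness of the Schwarzian derivative}

\begin{Lemma}\label{tight}
For $\kappa\in(0,4]$, the law $\PP$ has tight Schwarzian.
\end{Lemma}

\begin{proof}
Replacing $f$ by $f_{e^{i\theta}}$ multiplies $P_n$ by $e^{in\theta}$. So the $P_n$ are orthogonal in $L^2(\PP)$, and $\EE P_n^2=0$. We compute their norms from (F3) with $G=P_n$, in the usual way for Kirillov's action \cite{Kir}.

The derivative of $P_n$ along $\psi_t$ is a sum of two terms. The term that comes from $z^{1-n}\partial_z$ is a polynomial that is multiplied by $e^{2in\theta}$ under rotation, so it has mean zero. The term that comes from $v=z^{n+1}$ is the derivative along $f\mapsto f+tvf'$. This variation changes the left side $\mathcal P$ of (\ref{Pn}) at the rate $v\mathcal P'+2v'\mathcal P+\frac c{12}v'''$. Reading off the coefficient of $z^{n-2}$, we get
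$$\EE|P_n|^2=\frac c{12}(n^3-n)+2n,\qquad n\ge2 .$$

Let $\Theta=\sum_{n\ge2}P_nz^{n-2}$. The monomials are orthogonal in $A^2$, and $z^{n-2}$ has squared norm comparable to $n^{-3}$. Hence for every test functional,
$$\EE|\ell(\Theta)|^2=\sum_{n\ge2}|\ell(z^{n-2})|^2\,\EE|P_n|^2\le C\|\ell\|^2 .$$
The function $\Theta-\frac c{12}S_f$ is holomorphic in $\D$, and is $O(1+|f'|^2)$ near $\TT$. Since $f$ is a.s.\ bounded, (\ref{area}) shows that its norm in $A^2$ is a.s.\ finite. The two bounds give the lemma.
\end{proof}

\subsection{Adjacent arcs}

We write $|J|$ for the length of an arc $J$.

\begin{Lemma}\label{arcs}
Let $\kappa<4$. Let $J_n,J_n'$ be adjacent arcs whose lengths tend to $0$, and let $r_n=|h(J_n)|/|h(J_n')|$.
\begin{enumerate}
\item[(i)] If $|J_n|=|J_n'|$, then $(r_n)$ is tight in $(0,\infty)$.
\item[(ii)] If $|J_n|/|J_n'|\to0$, then $r_n\to0$ in probability.
\end{enumerate}
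\end{Lemma}

\begin{proof}
By (F1) we may assume that the arcs meet at $1$. Both conclusions are unchanged if $\PP$ is replaced by an equivalent measure, so we use the model in (F4). Let $k^\pm(a)$ be the lengths of the two arcs that start at $h(1)$ and have $m_2$-mass $a$. Put $b_n=m_1(J_n)/m_1(\TT)$ and $b_n'=m_1(J_n')/m_1(\TT)$. Up to an exchange of signs,
$$r_n=\frac{k^-(b_n\,m_2(\TT))}{k^+(b_n'\,m_2(\TT))}.$$
The pair $(b_n,b_n')$ tends to $(0,0)$ and is independent of $(m_2,h(1))$. By Lemma \ref{chaos} (i), the ratio $b_n/b_n'$ is tight in $(0,\infty)$ in case (i), and tends to $0$ in probability in case (ii). With probability close to one, $m_2(\TT)$ lies between two positive constants. Since $k^\pm$ are increasing, the claims follow from Lemma \ref{chaos} (ii), applied conditionally on $m_1$.
\end{proof}

\section{Singularity of the Welding}\label{singular}

We write $\PP^\psi$ for the law of $h\circ\psi$.

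\begin{proof}[Proof of Theorem \ref{general}]
Let $\PP$ be the law of $h$, and suppose that $\PP^\psi$ and $\PP$ are not mutually singular. By the Lebesgue decomposition, there is a Borel set $A$ with $\PP(A)>0$ such that the image of $\PP|_A$ under $h\mapsto h\circ\psi$ is absolutely continuous with respect to $\PP$. In particular, (\ref{comp}) holds for almost every $h\in A$. Let $f=f[h]$, and take $u,\ell_n,\ell_n',a_n,H_n$ from Theorem \ref{tests}.

A family of random variables that is tight under $\PP$ is tight under every finite measure that is absolutely continuous with respect to $\PP$. So both $\ell_n(S_{f*u})=\ell_n(S_{f[h\circ\psi]})$ and $\ell_n'(S_f)$ are tight under $\PP|_A$. Since $a_n\to\infty$, we get $H_n(f)\to0$ in measure on $A$. By Theorem \ref{tests} (i),
$$\EE[1_AH_n(f)]\to0 .$$
On the other hand, rotation invariance and (\ref{rot}) give
$$\EE[1_AH_n(f)]=\EE\int_0^{2\pi}1_A(h\circ R_\theta)\,H_n(f_{e^{i\theta}})\,\frac{d\theta}{2\pi}.$$
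By Theorem \ref{tests} (ii) and dominated convergence, the right side tends to $\PP(A)>0$. This is a contradiction.
\end{proof}

We return to the SLE$_\kappa$ welding.

\begin{Proposition}\label{one}
Let $\psi\in\Homeo\sem\WP$. If $\kappa<4$, or if $\kappa=4$ and $\psi$ is quasisymmetric, then $\PP^\psi$ and $\PP$ are mutually singular.
\end{Proposition}

\begin{proof}
For quasisymmetric $\psi$, apply Theorem \ref{general} with (F1) and Lemma \ref{tight}.

Suppose $\kappa<4$ and $\psi$ is not quasisymmetric. There are adjacent arcs $I_n,I_n'$ of equal length such that $|\psi(I_n)|/|\psi(I_n')|\to0$. Their lengths tend to $0$, because $\psi$ is a homeomorphism. Consider the function $h\mapsto|h(I_n)|/|h(I_n')|$. Under $\PP$ it is tight in $(0,\infty)$, by Lemma \ref{arcs} (i). Under $\PP^\psi$ it tends to $0$ in probability, by Lemma \ref{arcs} (ii) for the arcs $\psi(I_n),\psi(I_n')$. So no nonzero measure is dominated by both $\PP$ and $\PP^\psi$.
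\end{proof}

The effects of $\phi$ and $\psi$ might conceivably cancel in $\phi\circ h\circ\psi$. We exclude this by conjugating the rotation group.

\begin{proof}[Proof of Theorem \ref{main}]
Since $\WP$ is a group, the first assertion follows from (F2).

Let $\PP'$ be the law of $\phi\circ h\circ\psi$. Suppose that $\PP'$ and $\PP$ are not mutually singular, and let $\lambda\ne0$ be a measure dominated by both. Put
$$g_\theta=\psi^{-1}\circ R_\theta\circ\psi .$$
Right composition with $g_\theta$ is a continuous action of the circle on $\Homeo$. It preserves $\PP'$, by (F1). The induced action on $L^1(\PP')$ is strongly continuous, as one sees by approximating with bounded continuous functions. So the image $\lambda_\theta$ of $\lambda$ tends to $\lambda$ in total variation as $\theta\to0$.

Now $\lambda_\theta\le\PP^{g_\theta}$ and $\lambda\le\PP$. Hence $\PP^{g_\theta}$ and $\PP$ are not mutually singular for small $\theta$. By Proposition \ref{one}, $g_\theta\in\WP$ for small $\theta$, and therefore for all $\theta$. Lemma \ref{normalizer} gives $\psi\in\WP$.

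Finally, $h^{-1}$ has law $\PP$. So the law of $\psi^{-1}\circ h\circ\phi^{-1}$ is not singular with respect to $\PP$ either. By what we just proved, $\phi^{-1}\in\WP$.
\end{proof}

\no{\bf Remarks.}
\begin{enumerate}
\item If $\psi$ is quasisymmetric, so is $g_\theta$. The proof therefore gives the second assertion of Theorem \ref{main} at $\kappa=4$ for quasisymmetric $\phi$ and $\psi$.
\item For $\kappa<4$, the measures $\PP^{\psi_1}$ and $\PP^{\psi_2}$ are equivalent if $\psi_1\circ\psi_2^{-1}\in\WP$, and mutually singular otherwise.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{sym}]
Rotations preserve $\PP$ by (F1). For the converse, let $\Gamma$ be the group of all $g\in\Homeo$ with $\PP^g=\PP$. By Proposition \ref{one}, every $g\in\Gamma$ lies in $\WP$ and has a quasiconformal extension $u$. Lemma \ref{holo} (i) and rotation invariance give
$$\EE\,S_{f*u}(z)=S_{\id*u}(z),\qquad \EE\,S_f(z)=0 .$$
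The two expectations are equal by (\ref{comp}). So $\id*u$ is a M\"obius map, and so is $g$.

Thus $\Gamma$ is a group of M\"obius maps that contains the rotations. It is either the rotation group or the full M\"obius group of $\TT$. In the second case, the law of $(h^{-1}(1),h^{-1}(i),h^{-1}(-1))$ would be a M\"obius invariant probability measure on triples of distinct points. No such measure exists, so $\Gamma$ is the rotation group.

If $\phi\circ h\circ\psi$ has law $\PP$, then $\psi^{-1}\circ R_\theta\circ\psi\in\Gamma$ for all $\theta$. Comparing rotation numbers shows that $\psi$ commutes with every $R_\theta$. So $\psi$ is a rotation. Passing to $h^{-1}$ gives the same for $\phi$.
\end{proof}

We close with two questions. Our proof of Lemma \ref{arcs} uses a random walk whose drift vanishes at $\kappa=4$.

\begin{Question}
Does Lemma \ref{arcs} hold at $\kappa=4$? This would remove the assumption of quasisymmetry in that case.
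\end{Question}

The backward chordal SLE$_\kappa$ welding of \cite{RZ} is an involution of the extended real line that fixes $0$ and $\infty$. There is no rotation group to average over.

\begin{Question}
Which homeomorphisms $W$ fixing $0$ and $\infty$ preserve the measure class of the backward chordal SLE$_\kappa$ welding under conjugation by $W$?
\end{Question}

\appendixpage
\addappheadtotoc
\appendix

\section{Chaos Seen from a Typical Point}

Let $\gamma\in(0,2)$, and let $m$ be one of the measures in (F4). Sample $x$ from $m/m(\TT)$, and let $k^\pm(a)$ be the lengths of the two arcs that start at $x$ and have mass $a$. The next lemma is a weak form of the convergence to a quantum wedge in \cite{She}. We include a direct proof.

\begin{Lemma}\label{chaos}
\begin{enumerate}
\item[(i)] Let $J_n,J_n'$ be adjacent arcs that meet at $1$ and whose lengths tend to $0$. Then $m(J_n)/m(J_n')$ is tight in $(0,\infty)$ if $|J_n|=|J_n'|$, and tends to $0$ in probability if $|J_n|/|J_n'|\to0$.
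\item[(ii)] For each $\lambda>0$, the ratios $k^\pm(\lambda a)/k^+(a)$ are tight in $(0,\infty)$ as $a\to0$. Moreover $k^\pm(\eps a)/k^+(a)\to0$ in probability as $(\eps,a)\to(0,0)$. The same holds with $k^-(a)$ in the denominator.
\end{enumerate}
\end{Lemma}

\begin{proof}
In a M\"obius coordinate, and modulo additive constants, the field is the one with covariance $-2\log|x-y|$ on the line. So on a proper closed arc, $m$ can be coupled with the chaos of the field with covariance $2\log^+(10/|x-y|)$ so that the two measures differ by a positive continuous density. By monotonicity, the assertions are unaffected by such a density and by a bi-Lipschitz change of coordinate. They are also unaffected by an absolutely continuous change of law.

We may therefore let $m$ be this stationary chaos on the line, normalized to have mean Lebesgue measure. In (ii) we use the rooted law $\mathbf Q=m(dx)1_{[0,1]}(x)\,\PP(dm)$, where $\PP$ now denotes the law of $m$.

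We recall some standard facts \cite{RV}. The measure $m$ has no atoms and has full support. The mass of an interval has all negative moments and a moment of some order greater than $1$. For $r\le1$, on the interval $[-2,3]$,
\begin{equation}\label{scale}
m(r\,\cdot)\stackrel{d}{=}re^{\Omega_r}m(\cdot),
\end{equation}
where $\Omega_r$ is an independent Gaussian with variance $\frac{\gamma^2}2\log\frac1r$ and $\EE e^{\Omega_r}=1$. Part (i) follows at once.

For (ii), let $r$ be the power of $2$ with $r/2<k^+(a)\le r$. The probability that $r>1$ tends to $0$ with $a$. Let $m_{x,r}$ be the restriction of $m(x+r\,\cdot)$ to $[-1,1]$. Let $\mathcal D$ be a Borel set of measures on $[-1,1]$ that is invariant under multiplication by positive constants.

We sum over $r=2^{-j}$, cut $[0,1]$ into $2^j$ intervals, and use stationarity and (\ref{scale}). This gives
$$\mathbf Q(r\le1,\ m_{x,r}\in\mathcal D)=\EE\int_0^1m(dx)\,1_{\mathcal D}(m_{x,1})\sum_{j\ge0}p_j\big(m[x,x+\tfrac12],\,m[x,x+1]\big),$$
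where $p_j(s,t)$ is the probability that $s<ae^{-Y_j}\le t$. Here $Y_j$ has the law of $\Omega_r+\log r$ after weighting by $e^{\Omega_r}$. This is the law at time $j$ of a Gaussian random walk with drift $-(1-\gamma^2/4)\log2<0$. Such a walk spends an expected time at most $C(1+L)$ in any interval of length $L$. Hence
$$\mathbf Q(r\le1,\ m_{x,r}\in\mathcal D)\le C\,\EE\int_0^1m(dx)\,1_{\mathcal D}(m_{x,1})\Big(1+\log\frac{m[x,x+1]}{m[x,x+\frac12]}\Big).$$
The right side does not depend on $a$. By the moment bounds and H\"older's inequality it is a finite measure in $\mathcal D$. It is carried by measures with no atoms and full support.

Consequently the following two events have probability close to one, uniformly in small $a$:
\begin{align*}
m_{x,r}[-\delta,\delta]&<\lambda\, m_{x,r}[0,\tfrac12] &&\mbox{for fixed $\lambda$ and small $\delta$},\\
\min\big(m_{x,r}[-\delta,0],\,m_{x,r}[0,\delta]\big)&>\eps\, m_{x,r}[0,1] &&\mbox{for fixed $\delta$ and small $\eps$}.
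\end{align*}
We have $m_{x,r}[0,\frac12]<a\le m_{x,r}[0,1]$. So the first event gives $k^\pm(\lambda a)\ge\delta k^+(a)$, and the second gives $k^\pm(\eps a)\le2\delta k^+(a)$. By reflection, the same bounds hold with $k^-(a)$ on the right. The remaining upper bounds on $k^\pm(\lambda a)/k^+(a)$ follow from the lower bounds, applied with $(\lambda a,1/\lambda)$ in place of $(a,\lambda)$.
\end{proof}

\section{Conjugates of the Rotation Group}

\begin{Lemma}\label{normalizer}
Let $\psi\in\Homeo$. If $g_\theta=\psi^{-1}\circ R_\theta\circ\psi\in\WP$ for all $\theta$, then $\psi\in\WP$.
\end{Lemma}

\begin{proof}
By Shen's theorem, $w_\theta=\log|g_\theta'|$ belongs to $H^{1/2}(\TT)$. The chain rule gives
\begin{equation}\label{cocycle}
w_{\theta+\tau}=w_\theta\circ g_\tau+w_\tau .
\end{equation}
Composition with $g_\tau$ is a bounded operator on $H^{1/2}$ \cite{NS}. By the Lebedev--Milin inequality, $w\mapsto e^w$ maps bounded sets of $H^{1/2}$ to bounded sets of $L^2$.

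Suppose $\theta_n\to\theta$ and $(w_{\theta_n})$ is bounded in $H^{1/2}$. A subsequence converges weakly and almost everywhere to some $w$, and along it $e^{w_{\theta_n}}\to e^w$ in $L^1$. Since $g_{\theta_n}\to g_\theta$ uniformly, $w=w_\theta$. So the sets $\{\theta:\|w_\theta\|_{H^{1/2}}\le C\}$ are closed, and $\theta\mapsto w_\theta$ is weakly continuous on each of them.

By Baire's theorem one of these sets contains an interval. Finitely many translates of the interval cover the circle, so (\ref{cocycle}) shows that $w_\theta$ is bounded in $H^{1/2}$ for all $\theta$. Therefore
$$w=\frac1{2\pi}\int_0^{2\pi}w_\theta\,d\theta\in H^{1/2}.$$
Averaging (\ref{cocycle}) over $\theta$ gives $w=w\circ g_\tau+w_\tau$. This says that the finite measure $e^w|dz|$ is invariant under every $g_\tau$. Its image under $\psi$ is rotation invariant, so it is a multiple of arc length. Thus $\psi$ is absolutely continuous and $\log|\psi'|-w$ is constant. By Shen's theorem, $\psi\in\WP$.
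\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} L. Ahlfors and L. Bers. Riemann's mapping theorem for variable metrics. \emph{Ann. of Math.} 72 (1960).
\bibitem{ACSW} M. Ang, G. Cai, X. Sun and B. Wu. SLE loop measure and Liouville quantum gravity. Preprint, 2024.
\bibitem{AHS} M. Ang, N. Holden and X. Sun. The SLE loop via conformal welding of quantum disks. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{BJ} G. Baverez and A. Jego. Conformal welding and the matter--Liouville--ghost factorisation. arXiv:2502.17076.
\bibitem{Bec} J. Becker. Conformal mappings with quasiconformal extensions. In \emph{Aspects of Contemporary Complex Analysis}, Academic Press, 1980.
\bibitem{BP} J. Becker and Ch. Pommerenke. \"Uber die quasikonforme Fortsetzung schlichter Funktionen. \emph{Math. Z.} 161 (1978).
\bibitem{Cai} C. Cai. Closed response calculus for SLE weldings and Weil--Petersson K\"ahler geometry. arXiv:2609.29195.
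\bibitem{CW} M. Carfagnini and Y. Wang. Onsager--Machlup functional for SLE$_\kappa$ loop measures. arXiv:2311.00209.
\bibitem{CHY} G. Cho, V. O. Healey and J. Yum. Relative entropy and K\"ahler geometry of SLE weldings. arXiv:2611.35216.
\bibitem{FS} S. Fan and J. Sung. Quasi-invariance for SLE welding measures. arXiv:2502.15669.
\bibitem{GL} F. Gardiner and N. Lakic. \emph{Quasiconformal Teichm\"uller Theory}. Amer. Math. Soc., 2000.
\bibitem{JS} P. Jones and S. Smirnov. Removability theorems for Sobolev functions and quasiconformal maps. \emph{Ark. Mat.} 38 (2000).
\bibitem{KMS} K. Kavvadias, J. Miller and L. Schoug. Conformal removability of SLE$_4$. arXiv:2209.10532.
\bibitem{Kir} A. A. Kirillov. Geometric approach to discrete series of unirreps for Vir. \emph{J. Math. Pures Appl.} 77 (1998).
\bibitem{NS} S. Nag and D. Sullivan. Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle. \emph{Osaka J. Math.} 32 (1995).
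\bibitem{RV} R. Rhodes and V. Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11 (2014).
\bibitem{RS} S. Rohde and O. Schramm. Basic properties of SLE. \emph{Ann. of Math.} 161 (2005).
\bibitem{RZ} S. Rohde and D. Zhan. Backward SLE and the symmetry of the welding. arXiv:1307.2532.
\bibitem{She} S. Sheffield. Conformal weldings of random surfaces: SLE and the quantum gravity zipper. \emph{Ann. Probab.} 44 (2016).
\bibitem{Shen} Y. Shen. Weil--Petersson Teichm\"uller space. \emph{Amer. J. Math.} 140 (2018).
\bibitem{Slod} Z. Slodkowski. Holomorphic motions and polynomial hulls. \emph{Proc. Amer. Math. Soc.} 111 (1991).
\bibitem{TT} L. Takhtajan and L.-P. Teo. Weil--Petersson metric on the universal Teichm\"uller space. \emph{Mem. Amer. Math. Soc.} 183 (2006).
\bibitem{Wang} Y. Wang. Equivalent descriptions of the Loewner energy. \emph{Invent. Math.} 218 (2019).
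\bibitem{Zhan} D. Zhan. SLE loop measures. \emph{Probab. Theory Related Fields} 179 (2021).
\end{thebibliography}

\end{document}
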